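\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.2cm,right=2.2cm,top=2.4cm,bottom=2.4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\cS}{\mathcal S}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}
\newcommand{\e}{\mathbf e}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[The Brezis--Nirenberg bifurcation diagram]{Finiteness of the bifurcation diagram of the Brezis--Nirenberg problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the set of all solutions of
\[
-\Delta u=u^{\frac{N+2}{N-2}}+\lambda u,\quad u>0\quad\text{in }\Om,\qquad u=0\quad\text{on }\partial\Om,
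\]
where $\Om\subset\R^N$, $N\ge3$, is an arbitrary smooth bounded domain and $0\le\lambda<\lambda_1(\Om)$. We prove that this set has finitely many turning points, and that the number of solutions with a given Morse index and nullity changes at only finitely many values of $\lambda$. We also obtain power-logarithmic asymptotics for the blow-up rate and the linearized eigenvalues along concentrating branches. No nondegeneracy is assumed for the Robin function or the Green--Robin matrix. The proof continues the bubbles analytically in the logarithm of their width and uses quasi-analyticity, as in Ilyashenko's work on Dulac's problem.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Let $\Om\subset\R^N$, $N\ge3$, be a smooth bounded domain with first Dirichlet eigenvalue $\lambda_1$, and put $p=(N+2)/(N-2)$. The Brezis--Nirenberg problem is
\begin{equation}\label{BN}
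\begin{cases}
-\Delta u=u^p+\lambda u,\quad u>0&\text{in }\Om,\\
u=0&\text{on }\partial\Om.
\end{cases}
\end{equation}
It has no solution for $\lambda\ge\lambda_1$. For $N\ge4$ it has one for each $\lambda\in(0,\lambda_1)$ \cite{BN}, while solvability at $\lambda=0$ depends on the domain \cite{BC}. The solution set is not compact, because solutions may concentrate. Single bubbles were analyzed by Han \cite{Han} and Rey \cite{Rey}. Solutions with several bubbles were constructed in \cite{MP} for $N\ge5$, in \cite{MS} for $N=3$ and in \cite{PRV} for $N=4$. By the work of Druet and Laurain \cite{DL} and K\"onig and Laurain \cite{KL3,KL}, every concentrating sequence consists of finitely many separated interior bubbles of comparable widths.

The finer questions are how many solutions there are and what their Morse indices are. Index formulas were obtained for the slightly subcritical problem in \cite{BLR,GP,CKL}. Cao, Luo and Peng \cite{CLP} counted the concentrating solutions of \eqref{BN} for $N\ge6$. For $N=4$, Cingolani, Yang and Zhao \cite{CYZ} recently proved that their $m$-bubble families satisfy
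\begin{equation}\label{CYZ}
m+n_-(\mathcal H)\le\ind(u)\le\ind(u)+\nul(u)\le m+n_-(\mathcal H)+n_0(\mathcal H).
\end{equation}
Here $\mathcal H$ is the Hessian of the least eigenvalue $\Lambda$ of the Green--Robin matrix at the limiting configuration, where $\Lambda>0$ is assumed, and $n_-$, $n_0$ are its index and nullity.

These results determine the count or the index only under a nondegeneracy condition on a reduced function. If $\mathcal H$ is singular, \eqref{CYZ} does not say whether the index stabilizes as $\lambda\to0$. If $\Lambda=0$, the analysis in \cite{KL} gives only a bound for the blow-up rate. Longer expansions cannot settle these questions on a general domain, since a degeneracy might persist to all orders and an oscillating remainder would then decide the answer. One is thus led to ask whether the number of solutions, or their indices, can change infinitely often as the solutions concentrate. For a range of supercritical exponents this does happen, already in a ball \cite{GW}. Analytic bifurcation theory \cite{Dancer73,Dancer03} controls compact parts of the solution set, but not its concentrating ends.

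We show that at the critical exponent it never happens, in any dimension and on any domain.

\subsection{Main results}
Let $\cS\subset[0,\lambda_1)\times C(\overline\Om)$ be the set of pairs $(\lambda,u)$ solving \eqref{BN}, and put $E(u)=\int_\Om u^{p+1}$. As in \cite{CYZ}, let $\mu_1<\mu_2\le\cdots$ be the eigenvalues of
\begin{equation}\label{spec}
-\Delta\varphi=\mu(pu^{p-1}+\lambda)\varphi,\qquad\varphi\in H^1_0(\Om).
\end{equation}
Then $\ind(u)=\#\{\ell:\mu_\ell<1\}$ and $\nul(u)=\#\{\ell:\mu_\ell=1\}$. Write
\[
\cS_{j,k}(\lambda)=\{u:(\lambda,u)\in\cS,\ \ind(u)=j,\ \nul(u)=k\}.
\]
A point of $\cS$ with $\lambda>0$ is a \emph{turning point} if it has a neighborhood in $\cS$ homeomorphic to an interval and $\lambda$ has a strict local extremum there.

\begin{thm}\label{T1}
There are finitely many numbers $0=s_0<s_1<\dots<s_q=\lambda_1$ such that, for each interval $I=(s_{\nu-1},s_\nu)$ and each pair $(j,k)$, one of the following holds.
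\begin{itemize}
\item[(i)] There are an integer $n\ge0$ and continuous branches $u_1,\dots,u_n:I\to C(\overline\Om)$ such that, for every $\lambda\in I$, the set $\cS_{j,k}(\lambda)$ consists of the $n$ distinct functions $u_1(\lambda),\dots,u_n(\lambda)$.
\item[(ii)] The set $\cS_{j,k}(\lambda)$ is uncountable for every $\lambda\in I$.
\end{itemize}
Only finitely many pairs $(j,k)$ occur on $I$, and \textup{(i)} always holds when $k=0$. Moreover, $\cS$ has finitely many turning points.
\end{thm}

In particular, the number of positive solutions is independent of $\lambda$ for small $\lambda>0$. So is the number of nondegenerate solutions of each index, and the latter is finite. Alternative (ii) cannot be removed: in an annulus with $N\ge4$, the least energy solutions are nonradial for small $\lambda$ \cite{BN}. The next theorem also controls such continuous families.

\begin{thm}\label{T2}
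The bifurcation diagram $\{(\lambda,E(u)):(\lambda,u)\in\cS\}$ is a finite union of points and of graphs of real-analytic functions on open intervals. In particular, the number of energy levels of \eqref{BN} is bounded independently of $\lambda\in[0,\lambda_1)$.
\end{thm}

Our last result describes the ends of the branches. Set
\[
\gamma=\frac{N-2}2,\qquad\alpha=(N(N-2))^{\gamma/2},\qquad
U_{\delta,\xi}(x)=\frac{\alpha\,\delta^\gamma}{(\delta^2+|x-\xi|^2)^\gamma},\qquad U=U_{1,0}.
\]

\begin{thm}\label{T3}
Let $u(\lambda)$ be a branch from Theorem~\ref{T1}\textup{(i)}, and let $\lambda$ tend to an endpoint $\lambda_0$ of $I$. Either $u(\lambda)$ converges in $C^1(\overline\Om)$, or it has local maximum points $\xi_1,\dots,\xi_m$, with values $\alpha\delta_i^{-\gamma}$, such that
\[
u\le C\sum_iU_{\delta_i,\xi_i},\qquad\xi_i\to\xi_i^0\in\Om,\qquad\rho:=\delta_1\to0,\qquad\delta_i/\rho\to t_i\in(0,\infty).
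\]
In the second case, let $\zeta$ be $\lambda-\lambda_0$, a component of $\xi_i-\xi_i^0$, or $\mu_\ell-1$ for an eigenvalue tending to $1$. Then either $\zeta$ vanishes identically near $\lambda_0$, or
\begin{equation}\label{rate}
\zeta=(c+o(1))\,\rho^{q_1}|\log\rho|^{q_2},\qquad c\ne0,\quad q_1,q_2\in\mathbb Q.
\end{equation}
No subsequence is taken in these limits.
\end{thm}

\begin{Rem}
For $N=4$ and a null direction of $\mathcal H$, the expansion in \cite{CYZ} reads $\mu_\ell-1=o(\rho^4)$. Along the branches above, Theorem~\ref{T3} shows that this quantity is identically zero or has a leading term, and hence a fixed sign. Our results are qualitative. They do not compute $n$, $c$, $q_1$ or $q_2$, and they do not decide uniqueness for all $\lambda$ in convex domains.
\end{Rem}

\subsection{Main difficulties and proof strategy}
Near a concentrating solution, \eqref{BN} reduces to finitely many equations in bounded parameters $z$ and one large parameter $T=\log\rho^{-1}+O(1)$. Logarithms prevent these equations from being analytic at $\rho=0$. The same difficulty arises for limit cycles near a hyperbolic polycycle. There Ilyashenko \cite{Il} extended the return map to a large complex domain, in which it is determined by its asymptotic series; see also \cite{Sp}. We borrow this idea. A related local finiteness question for harmonic maps is studied in the recent preprint \cite{HM}.

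\medskip
\noindent\textbf{Necks of complex length.}
We cut the solution into bubble cores, necks and an outer part, and match Cauchy data as in \cite{MPac}. On the necks we use a boundary value problem of Shilnikov type \cite{Sh}. The power $u^p$ has a branch point at zero, which obstructs complex continuation. However, $\delta^{-\gamma}|x-\xi|^{N-2}u$ is close to a positive constant on the whole neck, and it remains so along suitable complex paths. This allows us to treat all dimensions at once.

\medskip
\noindent\textbf{The expansion to all orders.}
We do not compute the asymptotic series. The exponents of harmonic functions are integers, so the linear neck equation has period $2\pi i$. We deduce that the $n$-th difference of the neck map, with step $2\pi i$, is $O(\rho^n)$. This bound alone forces an expansion in powers of $\rho$ and $\log\rho$.

\medskip
\noindent\textbf{Finiteness.}
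Quasi-analyticity permits Weierstrass preparation in the variables $z$. We then adapt \L ojasiewicz's decomposition of semianalytic sets \cite{Lo} to split each end of $\cS$ into finitely many connected manifolds of constant index and nullity.

\medskip
Section~\ref{S2} collects the compactness theorem and the function-theoretic tools. Sections~\ref{S3} and~\ref{S4} treat the necks and the reduction. The three theorems are proved in Sections~\ref{S5}--\ref{S7}.

\section{Notation and preliminaries}\label{S2}

\subsection{Compactness}
Let $\phi_1>0$ be a first eigenfunction, and let $G_\lambda$ be the Dirichlet Green function of $-\Delta-\lambda$. The following lemma assembles known results.

\begin{lem}\label{comp}
Every sequence $(\lambda_k,u_k)\in\cS$ has a subsequence along which $\lambda_k\to\lambda_0$ and one of the following holds.
\begin{itemize}
\item[(a)] $u_k\to u_0$ in $C^1(\overline\Om)$, where $(\lambda_0,u_0)\in\cS$ or $(\lambda_0,u_0)=(\lambda_1,0)$.
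\item[(b)] $\lambda_0<\lambda_1$, and there are points $\xi_{i,k}$ tending to distinct $\xi_i^0\in\Om$ and widths $\delta_{i,k}\to0$, $1\le i\le m$, with $\log(\delta_{1,k}/\delta_{i,k})\to\ell_i^0\in\R$ and $u_k\le C\sum_iU_{\delta_{i,k},\xi_{i,k}}$. The functions $v_{i,k}(y)=\delta_{i,k}^\gamma u_k(\xi_{i,k}+\delta_{i,k}y)$ satisfy
\begin{equation}\label{gauge}
v_{i,k}(0)=\alpha,\qquad\nabla v_{i,k}(0)=0,
\end{equation}
and converge to $U$ in $C^1_{\rm loc}(\R^N)$.
\end{itemize}
\end{lem}

\begin{proof}
A bounded sequence subconverges in $C^1$. If the limit is zero, then $u_k/\|u_k\|_\infty$ subconverges to a positive eigenfunction, so $\lambda_0=\lambda_1$. Now suppose $M_k=\|u_k\|_\infty\to\infty$.

Conclusion (b) is \cite[Proposition~3.1]{KL3} when $N=3$ and $\lambda_0<\lambda_1$; see also \cite{DL}. It is \cite[Proposition~2.1]{KL} when $N\ge4$ and $0<\lambda_k\to0$.

For the other cases, note that testing with $\phi_1$ bounds $\int u_k\phi_1$. Since $(t^p+\lambda t)/t^p$ is nonincreasing, the moving plane estimate of \cite{FLN} (see also \cite{Han}) bounds $u_k$ in a fixed neighborhood of $\partial\Om$. If $\lambda_k\equiv0$, (b) is then Schoen's theorem that interior blow-up is isolated and simple; see \cite[Sections~2--4]{Li}. This case is needed only for the value $\lambda=0$ in Theorem~\ref{T2}.

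If $N\ge4$ and $\lambda$ stays in a compact subset of $(0,\infty)$, positive solutions of $-\Delta u=u^p+\lambda u$ in a ball are uniformly bounded in a smaller ball \cite{NTZ}. Hence the case $N\ge4$, $\lambda_0>0$ does not occur.

It remains to exclude $\lambda_0=\lambda_1$ for $N=3$. Let $D_k$ be a small ball of fixed radius about a maximum point. The inequality $\max_{B_R}u\cdot\min_{B_{2R}}u\le CR^{2-N}$ holds for positive solutions of $-\Delta u=u^p+u$ in $B_{3R}$ with $\max_{B_R}u\ge1$ \cite{LZ}. After rescaling, it gives $\min_{D_k}u_k\le C/M_k$. For $y\in D_k$ we have $G_0(\cdot,y)\ge c\phi_1$, so the Neumann series gives $G_{\lambda_k}(\cdot,y)\ge c\phi_1/(\lambda_1-\lambda_k)$. The gradient estimate at the maximum point gives $\int_{D_k}u_k^p\ge c/M_k$. Green's representation now yields $\lambda_1-\lambda_k\ge c$, a contradiction.
\end{proof}

We say that the subsequence converges to the \emph{limit point} $P=u_0$, or $P=(\xi_i^0,\ell_i^0)_{i\le m}$, over $\lambda_0$. Configurations that differ by relabeling the bubbles are identified. The limit point is unique: in case (b) the $\xi_i^0$ are the blow-up points, and the maximum of $u_k$ near $\xi_i^0$ is $(\alpha+o(1))\delta_{i,k}^{-\gamma}$. We topologize the limit points over $\lambda_0$ as a subset of the disjoint union of $C^1(\overline\Om)$ and the configuration spaces. This space is second countable.

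\subsection{Dulac maps}
For $C\ge1$ let
\[
\HH_C=\{T\in\mathbb C:\re T>C(1+|\im T|)^{1/2}\}.
\]
On this domain $|T|$ is polynomially bounded in terms of $\re T$. In the next two lemmas, functions may take values in a complex Banach space. The first is the Phragm\'en--Lindel\"of argument of \cite{Il}.

\begin{lem}\label{PL}
For each $C$ there is $C'$ with the following property. If $f$ is holomorphic on $\HH_C$, $\|f\|\le M$, and $f(x+i\pi)=O(e^{-nx})$ as $x\to+\infty$ for some $n\ge0$, then $\|f(T)\|\le Me^{-n\re T/2}$ on $\HH_{C'}$.
\end{lem}

\begin{proof}
For large $c$, the map $\Phi(z)=z+i\pi+c(1+z)^{1/2}$ sends $\{\re z\ge0\}$ into $\HH_C$. Indeed, $\re\Phi\ge c|1+z|^{1/2}/\sqrt2$ and $1+|\im\Phi|\le(6+c)|1+z|$. The function $e^{nz}f(\Phi(z))$ has exponential type, is bounded on the positive real axis, and is bounded by $M$ on the imaginary axis. The Phragm\'en--Lindel\"of theorem, applied in each quadrant and then in the half-plane, bounds it by $M$.

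If $C'$ is large and $T\in\HH_{C'}$, the map $z\mapsto T-i\pi-c(1+z)^{1/2}$ sends the disc $|z-T|\le\re T/2$ into itself. Hence $T=\Phi(z)$ for some $z$ with $\re z\ge\re T/2$.
\end{proof}

Put $\mathsf Df(T)=f(T+2\pi i)-f(T)$. The next lemma produces an expansion from difference estimates.

\begin{lem}\label{crit}
Let $f$ be bounded and holomorphic on $\HH_C$. Suppose that $\mathsf D^nf(x)=O(e^{-nx})$ as $x\to+\infty$, for every $n$. Then there are polynomials $P_j$, with $P_0$ constant, such that for every $n$
\[
f(T)-\sum_{j\le n}P_j(T)e^{-jT}=O(e^{-n\re T})\quad\text{on }\HH_{C'}.
\]
\end{lem}

\begin{proof}
Fix $n\ge2$ and form the Newton polynomial
\[
\tilde f(T,\tau)=\sum_{j<n}\binom\kappa j\mathsf D^jf(T),\qquad\kappa=\frac{\tau-T}{2\pi i}.
\]
Then $\tilde f(T,T)=f(T)$, and Pascal's rule gives
\[
\tilde f(T+2\pi i,\tau)-\tilde f(T,\tau)=\binom{\kappa-1}{n-1}\mathsf D^nf(T).
\]
Let $q(T)$ be the coefficient of a power of $\tau$ in $\tilde f$. It grows at most polynomially in the half-strip $0\le\im T\le2\pi$, and $\mathsf Dq(x)=O(e^{-(n-1/2)x})$.

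Regard $q$ as a function of $\zeta=e^{-T}$ on a small disc $|\zeta|<\epsilon$ slit along the positive axis. It has at most polylogarithmic growth at $0$, so Cauchy's formula gives
\[
q=q_0(\zeta)+\int_0^\epsilon\frac{J(y)}{y-\zeta}\,dy,\qquad J(y)=O(y^{n-1/2}).
\]
Here $q_0$ is holomorphic in the disc and $J$ is a constant multiple of the jump. For $\zeta<0$, insert
\[
\frac1{y-\zeta}=\sum_{j\le n-2}\frac{\zeta^j}{y^{j+1}}+\frac{\zeta^{n-1}}{y^{n-1}(y-\zeta)}.
\]
This shows that $q$ is a polynomial in $\zeta$ up to $O(|\zeta|^{n-1})$. Therefore
\[
f(T)=\sum_{j\le n-2}P_j(T)e^{-jT}+O(e^{-(n-3/2)\re T})\qquad\text{for }\im T=\pi.
\]
Such an expansion is unique, so the $P_j$ do not depend on $n$. Since $f$ is bounded, $P_0$ is constant, and the remainder is therefore bounded on $\HH_C$. By Lemma~\ref{PL} it is $O(e^{-(n-2)\re T/2})$ on $\HH_{C'}$. As $n$ is arbitrary, the lemma follows.
\end{proof}

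Let $X,Y$ be complexifications of real Banach spaces, and let $z_0\in X$ be real. A \emph{Dulac map} at $z_0$ is a holomorphic map $f:V\times\HH_C\to Y$, where $V$ is a ball about $z_0$, which is real for real arguments and satisfies, uniformly on $V\times\HH_C$ for each $n$,
\begin{equation}\label{dulac}
f(z,T)=\sum_{j\le n}T^{k_j}g_j(z,1/T)e^{-jT}+O(e^{-n\re T}).
\end{equation}
Here $k_j\in\mathbb Z$, $k_0=0$, and each $g_j$ is bounded and holomorphic on $V\times\{|\varsigma|<1/C\}$. We write $f(z,\infty)=g_0(z,0)$. We work with germs, so $V$ may be shrunk and $C$ increased. Holomorphic maps of $z$ alone that are real for real $z$ are Dulac, and so is $e^{-T}$.

\begin{lem}\label{closure}
\textup{(i)} Dulac maps are closed under sums, products, differentiation, and the shift $T\mapsto T+\ell$, where $\ell$ is a new variable near a real number. If $f$ is Dulac at $z_0$ and $g$ is Dulac at $f(z_0,\infty)$, then $g(f(z,T),T)$ is Dulac.

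\textup{(ii)} Let $F(w,z,T)$ be Dulac, with $F=0$ and $\partial_wF$ invertible at $(w_0,z_0,\infty)$. Then $F=0$ has a unique solution $w(z,T)$ near $w_0$, and this solution is Dulac.

\textup{(iii)} A scalar Dulac function $f\not\equiv0$ can be written $f=T^ke^{-jT}\tilde f$, where $j,k\in\mathbb Z$, $\tilde f$ is Dulac and $\tilde f(\cdot,\infty)\not\equiv0$.
\end{lem}

\begin{proof}
(i) Sums and products are immediate. Derivatives are handled by Cauchy's estimates, and the shift by $(T+\ell)^{-1}=T^{-1}/(1+\ell T^{-1})$. For composition, let $f_0$ be the term $j=0$ of $f$, so that $f-f_0=O(e^{-\re T/2})$. After one shrinking of the domain, $f$ and $f_0$ take values in a small ball well inside the domain of $g$. Insert the expansion of $g$, and apply Taylor's formula at $f_0$ to each of its coefficients.

(ii) The map $F$ tends to $F(\cdot,\cdot,\infty)$ uniformly on $\HH_C$ as $C\to\infty$. The contraction principle gives a unique holomorphic solution $w$, together with the estimate $\|w-\tilde w\|\le c\|F(\tilde w,z,T)\|$ for $\tilde w$ near $w_0$. Solve the equation for the leading term by the holomorphic implicit function theorem in $(z,1/T)$. Each further coefficient is then obtained, on the same domain, by applying the inverse of the leading derivative to an expression in the preceding coefficients. Taking $\tilde w$ to be a partial sum proves \eqref{dulac} for large $\re T$. On the remaining bounded part of $\HH_C$ there is nothing to prove.

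(iii) If all $g_j$ vanish, then $f\equiv0$ by Lemma~\ref{PL}. Otherwise, divide by the exponential of the first nonzero term and by its leading power of $T$.
\end{proof}

By (iii), a nonzero Dulac function of $T$ alone has no large real zeros. Quotients of such functions thus form a field $\KK$ of real-analytic germs at $+\infty$. Let $\overline\KK$ be the set of real-analytic germs at $+\infty$ that are algebraic over $\KK$.

\begin{lem}\label{hardy}
The set $\overline\KK$ is a field closed under differentiation. Each nonzero element is $(c+o(1))e^{-q_1T}T^{q_2}$, with $c\ne0$ and $q_1,q_2\in\mathbb Q$.
\end{lem}

\begin{proof}
Analytic germs form an integral domain, so the algebraic elements form a field. In particular, nonzero elements have no large zeros. Differentiating a minimal polynomial shows that the field is closed under $d/dT$. Hence every element is eventually monotone and has a limit in $[-\infty,\infty]$. In a nontrivial relation $\sum c_j\zeta^j=0$ with $\zeta\ne0$ and $c_j\in\KK$, two nonzero terms must therefore have a ratio with a finite nonzero limit. Apply Lemma~\ref{closure}(iii) to their coefficients.
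\end{proof}

\subsection{Decomposition into cells}
Let $W$ be a neighborhood of $0$ in $\R^n$. A subset of $W\times(T_0,\infty)$ is \emph{basic} if it is defined by prescribing the signs ($+$, $0$ or $-$) of finitely many Dulac functions.

\begin{Prop}\label{cells}
Let finitely many scalar Dulac functions at $0\in\R^n$ be given. There are arbitrarily small open neighborhoods $W$ of $0$ such that, for large $T_0$, the set $W\times(T_0,\infty)$ has a finite partition into basic sets, called cells, with the following properties.
\begin{itemize}
\item[(i)] Each given function has constant sign on each cell.
\item[(ii)] Each cell is connected. It is open in a set $\{Q_1=\dots=Q_d=0\}$, where $d\le n$ and the $Q_i$ are Dulac functions with independent differentials on the cell. In particular, it is an analytic manifold of dimension $n+1-d$.
\item[(iii)] A one-dimensional cell is an analytic graph $z=z(T)$, $T>T_0$, with $z(T)\to0$. For every scalar Dulac function $g$ we have $g(z(T),T)\in\overline\KK$.
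\end{itemize}
These properties persist when the cells are truncated by increasing $T_0$.
\end{Prop}

\begin{proof}
We use induction on $n$. The case $n=0$ follows from Lemma~\ref{closure}(iii). For $n\ge1$, discard the zero functions. By the same lemma and a linear change of $z=(z',z_n)$, we may assume that $f(0,z_n,\infty)\not\equiv0$ for each given $f$. Choose a small $\eta$ such that none of these functions of $z_n$ vanishes for $0<|z_n|\le\eta$.

For $z'$ small and $T\in\HH_C$ with $C$ large, the zeros of $f$ in $|z_n|<\eta$ are the roots of a monic polynomial in $z_n$. Their power sums are
\[
\frac1{2\pi i}\oint_{|z_n|=\eta}z_n^k\,\frac{\partial_{z_n}f}{f}\,dz_n,
\]
which are Dulac in $(z',T)$ by Lemma~\ref{closure}(i). Hence the polynomial has Dulac coefficients, and its roots tend to $0$ as $(z',T)\to(0,\infty)$. It differs from $f$ by a nonvanishing factor, which has constant sign at real points.

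Let $\mathcal P$ consist of these polynomials and all their nonconstant $z_n$-derivatives, and let $Q$ be the product of the members of $\mathcal P$. Apply the induction hypothesis to the principal subresultant coefficients of $Q$ and $\partial_{z_n}Q$. Take the neighborhood $W'$ so small, and $T_0$ so large, that all roots of $Q$ lie in $|z_n|<\eta$. Put $W=W'\times(-\eta,\eta)$.

Over each cell of the base, the number of distinct complex roots of $Q$ is constant. Its real roots are thus continuous functions, with constant multiplicity in each member of $\mathcal P$ \cite[Chapter~5]{BPR}. Take their graphs and the complementary bands as the new cells. They are connected and satisfy (i). Each graph is a simple root of some $P\in\mathcal P$, which gives (ii).

By Thom's lemma \cite{BPR}, prescribing the signs of all members of $\mathcal P$ defines a connected subset of each fiber. Adjacent graphs and bands have different signs, because $Q$ vanishes only on the graphs. Hence distinct cells over one base cell have different signs, and the cells are basic.

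A one-dimensional cell is the graph of a root of some $P\in\mathcal P$ over a one-dimensional base cell, so $z(T)\to0$. Let $\zeta_\nu$ be all the roots of $P$. For large $T$, the restriction of $g$ to the cell is a root of $\prod_\nu(X-g(z',\zeta_\nu,T))$. This polynomial has Dulac coefficients, because its power sums are $(2\pi i)^{-1}\oint g^kP^{-1}\partial_{z_n}P\,dz_n$. By induction these coefficients restrict to elements of $\overline\KK$. This proves (iii).
\end{proof}

\section{Necks of complex length}\label{S3}

We treat \eqref{BN} and \eqref{spec} together, as the system
\begin{equation}\label{system}
-\Delta\mathbf u=F_0(\mathbf u)+F_1(\mathbf u),\qquad\mathbf u=(u,\varphi),\quad
F_0=(\lambda u,\mu\lambda\varphi),\quad F_1=(u^p,\mu pu^{p-1}\varphi).
\end{equation}
The maps $F_0$ and $F_1$ are homogeneous of degrees $1$ and $p$.

Fix $s>N/2+3$ with $s+1/2\in\mathbb N$. Let $H=H^s(\mathbb S^{N-1};\mathbb C^2)$ and $\e=(\alpha,0)\in H$. Let $B$ act as multiplication by $j$ on spherical harmonics of degree $j$, and put
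\[
A=B+N-2,\qquad K=(A+B)^{-1}.
\]
Then $K$ is compact on $H$ and $\|K\|\le1$. The operators $e^{-tA}$ and $e^{-tB}$ are strongly continuous contractions for $\re t\ge0$, and
\begin{equation}\label{period}
e^{-2\pi iA}=e^{-2\pi iB}=\mathrm I,\qquad e^{-tB}\e=\e.
\end{equation}

On the annulus $R\delta\le|x-\xi|\le r$, write $x=\xi+re^{-t}\theta$ and set
\begin{equation}\label{h}
h(t,\theta)=\delta^{-\gamma}|x-\xi|^{N-2}\mathbf u(x),\qquad0\le t\le L:=\log\frac r{R\delta}.
\end{equation}
Then \eqref{system} becomes
\[
-(\partial_t+A)(\partial_t-B)h=F(t,h):=r^2e^{-2t}F_0(h)+R^{-2}e^{2(t-L)}F_1(h).
\]
Split $h=h^++h^-$, where $h^+=K(B-\partial_t)h$ and $h^-=K(A+\partial_t)h$. With $a=h^+(0)$ and $b=h^-(L)$, the equation is equivalent to
\begin{equation}\label{neck}
\begin{aligned}
h^+(t)&=e^{-tA}a+\int_0^te^{-(t-\tau)A}KF(\tau,h(\tau))\,d\tau,\\
h^-(t)&=e^{-(L-t)B}b+\int_t^Le^{-(\tau-t)B}KF(\tau,h(\tau))\,d\tau.
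\end{aligned}
\end{equation}
Since $H^s$ is a Banach algebra, we can fix $\eta>0$ such that $F_0$ and $F_1$ are bounded and holomorphic for $\|h-\e\|<5\eta$, $|\lambda|<2\lambda_1$ and $|\mu|<2$. We also require $\|h-\e\|_\infty<\alpha/2$ on this ball.

\begin{Prop}\label{neckprop}
Let $r$ and $1/R$ be sufficiently small. For $\|a\|<\eta$, $\|b-\e\|<\eta$ and $L>0$, problem \eqref{neck} has a unique solution with $\sup_t\|h(t)-\e\|\le4\eta$. It depends continuously on the data. Its boundary values
\[
\mathcal N=(\mathcal N_0,\mathcal N_1)(a,b,\lambda,\mu,L):=(h(0),h(L))
\]
extend to a Dulac map, with $L$ as the large variable. For real data and large $L$, the integral of $u^{p+1}$ over the annulus is real-analytic in the data and $L$.
\end{Prop}

\begin{proof}
\emph{Step 1: solving along a path.}
Let $L$ be complex. Let $\Gamma$ be a polygonal path from $0$ to $L$ along which $\re t$ is nondecreasing, and let $\sigma$ be a piecewise constant complex function on $\Gamma$. Consider \eqref{neck} with the integrals taken along $\Gamma$ and with $F$ replaced by $\sigma F$. Suppose that
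\begin{equation}\label{length}
\int_\Gamma|\sigma|\,\bigl(|e^{-2t}|+|e^{2(t-L)}|\bigr)\,|dt|\le3.
\end{equation}
All the propagators are contractions. On the ball $\|h-\e\|\le4\eta$ of $C(\Gamma;H)$, the integral terms therefore have size and Lipschitz constant $O(r^2+R^{-2})$. For small $r$ and $1/R$ there is a unique solution in this ball, and it satisfies $\|h-\e\|\le3\eta$. It is holomorphic in $a,b,\lambda,\mu$ and in the values of $\sigma$. Taking $\Gamma=[0,L]$ and $\sigma=1$ proves the first two assertions.

Let $\Gamma_L$ be the path with vertices
\[
0,\qquad\tfrac12\re L,\qquad\tfrac12\re L+i\im L,\qquad L.
\]
For $\sigma=1$, the integral in \eqref{length} is at most $1+2|\im L|e^{-\re L}$. This is less than $2$ on $\HH_C$ for large $C$. Thus $\Gamma_L$ defines a bounded extension of $\mathcal N$ to $L\in\HH_C$.

\emph{Step 2: holomorphy in $L$.}
First replace $a,b,F$ by their projections onto the harmonics of degree at most $J$. Then \eqref{neck} is a boundary value problem for a finite-dimensional holomorphic differential equation, and Step 1 applies uniformly in $J$. A solution along a simple path extends holomorphically to a neighborhood of that path. It therefore solves the same problem along nearby paths with the same endpoints. By uniqueness, its boundary values do not change under a homotopy through simple paths allowed in Step 1.

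For $L$ near $L_0$, we may thus replace the two interior vertices of $\Gamma_L$ by those of $\Gamma_{L_0}$. After an affine parametrization of each segment, the fixed point problem depends holomorphically on $L$. Hence the truncated map $\mathcal N^J$ is holomorphic. The projections converge strongly and the contraction is uniform, so $\mathcal N^J\to\mathcal N$ pointwise and boundedly. It follows that $\mathcal N$ is holomorphic.

The same argument applies to
\[
R^{-N}\int_{\Gamma_L}e^{N(t-L)}\int_{\mathbb S^{N-1}}h_1^{p+1}\,d\theta\,dt,
\]
where $h_1$ is the first component of $h$. For real $L$, this is the integral of $u^{p+1}$ over the annulus.

\emph{Step 3: differences.}
Let $L$ be real and large, and fix $n$. Divide the vertical part of $\Gamma_{L+2\pi in}$ into $n$ segments of length $2\pi$. Put $\sigma=\sigma_j$ on the $j$-th segment and $\sigma=1$ on the horizontal parts. Condition \eqref{length} holds whenever
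\[
|\sigma_j|<e^L/(4\pi n),\qquad1\le j\le n.
\]
The boundary values $\mathcal N(\sigma_1,\dots,\sigma_n)$ are holomorphic and uniformly bounded on this polydisc.

If $\sigma_j=0$, then by \eqref{period} both $h^+$ and $h^-$ take the same values at the two ends of the $j$-th segment. The coefficients of $F$ have period $2\pi i$, so this segment can be deleted. For $\sigma\in\{0,1\}^n$, the value $\mathcal N(\sigma_1,\dots,\sigma_n)$ is therefore the value of the original map at $L+2\pi i\sum_j\sigma_j$. Cauchy's estimates give
\[
\mathsf D^n\mathcal N(L)=\int_{[0,1]^n}\partial_{\sigma_1}\cdots\partial_{\sigma_n}\mathcal N(\sigma_1,\dots,\sigma_n)\,d\sigma=O(e^{-nL}),
\]
uniformly in $(a,b,\lambda,\mu)$. Now apply Lemma~\ref{crit}, with values in the Banach space of bounded holomorphic maps of these four variables.
\end{proof}

\section{The finite-dimensional reduction}\label{S4}

\subsection{Concentrating solutions on the necks}
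Fix a limit point $P=(\xi^0,\ell^0)$ of type (b) over $\lambda_0$. Let $r$ be so small that the balls $B(\xi_i^0,4r)$ are disjoint and lie in $\Om$. Put
\[
g^P=\alpha(N-2)|\mathbb S^{N-1}|\sum_ie^{-\gamma\ell_i^0}G_{\lambda_0}(\cdot,\xi_i^0).
\]
For a sequence converging to $P$, define $h_{i,k}$ and $L_{i,k}$ by \eqref{h}, with center $\xi_{i,k}$, width $\delta_{i,k}$ and $\varphi=0$.

\begin{lem}\label{capture}
We have $\delta_{1,k}^{-\gamma}u_k\to g^P$ in $C^2$ on compact subsets of $\overline\Om\setminus\{\xi_i^0\}$, and smoothly on those that lie in $\Om$. The data $(h^+_{i,k}(0),h^-_{i,k}(L_{i,k}))_{i\le m}$ converge to a limit $w^P$, which depends only on $P,r,R$ and is continuous in $P$. If $r$ and $1/R$ are small, locally uniformly in $P$ and independently of the sequence, then
\begin{equation}\label{small}
\limsup_{k\to\infty}\ \sup_{0\le t\le L_{i,k}}\bigl(\|h^+_{i,k}(t)\|+\|h^-_{i,k}(t)-\e\|\bigr)<\eta.
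\end{equation}
\end{lem}

\begin{proof}
We omit the indices $i,k$ on $h$ and $L$. By the upper bound in Lemma~\ref{comp}(b), $h$ is bounded on a slightly longer cylinder. Harnack's inequality and interior estimates then bound all derivatives of $h$ and $F_1(h)$. Thus $\|F\|\le C(e^{-2t}+e^{2(t-L)})$.

We have $A\ge1$, and $B\ge1$ on nonconstant harmonics. The mean of $h^-$ has derivative $O(\|F\|)$. Let $\beta_k$ be this mean at $t=L/2$. Then \eqref{neck} gives
\begin{equation}\label{middle}
\|h^+(t)\|+\|h^-(t)-\beta_k\|\le C\bigl(e^{-t/2}+e^{-(L-t)/2}\bigr).
\end{equation}
Since $v_{i,k}\to U$, we have $h(L-\tau)\to(1+R^{-2}e^{-2\tau})^{-\gamma}\e$ smoothly for bounded $\tau$. Letting $\tau\to\infty$ in \eqref{middle} shows that $\beta_k\to\e$.

By elliptic estimates, $\delta_{1,k}^{-\gamma}u_k$ subconverges away from the points to a solution $g$ of $-\Delta g=\lambda_0g$ that vanishes on $\partial\Om$. By \eqref{middle}, $|x-\xi_i^0|^{N-2}g\to\alpha e^{-\gamma\ell_i^0}$ as $x\to\xi_i^0$. Hence $g-g^P$ has removable singularities, and it vanishes because $\lambda_0<\lambda_1$.

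This identifies the limits of $h^\pm$ at both ends of the neck, and so identifies $w^P$. On their half-cylinders these limits are uniformly as close to $(0,\e)$ as we wish, if $r$ and $1/R$ are small. The required smallness depends only on $g^P$ and $U$. Estimate \eqref{middle} controls the rest of the neck, and \eqref{small} follows.
\end{proof}

Fix such $r$ and $R>2$, also satisfying Proposition~\ref{neckprop}. We require in addition that $-\Delta-pU^{p-1}$ be invertible on $B_R$ with Dirichlet conditions. By strict domain monotonicity of the eigenvalues, this excludes at most countably many $R$.

\subsection{The cores and the outer region}
Consider the core problem
\begin{equation}\label{core}
-\Delta v=F_1(v)+\delta_i^2F_0(v)\quad\text{in }B_R,\qquad v(R\theta)=\psi(\theta),
\end{equation}
and the outer problem
\begin{equation}\label{outer}
-\Delta g=F_0(g)+\delta_1^2F_1(g)\quad\text{in }\Om\setminus\bigcup_i\overline{B(\xi_i,r)},\qquad
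g|_{\partial\Om}=0,\quad g(\xi_i+r\theta)=\chi_i(\theta).
\end{equation}
At $(\xi,\lambda,\mu)=(\xi^0,\lambda_0,1)$ and $\delta_i^2=0$, the functions $(U,0)$ and $(g^P,0)$ solve these problems with their own boundary values.

\begin{lem}\label{DtN}
For data near these values, \eqref{core} and \eqref{outer} have locally unique solutions. The quantities
\[
\mathcal C=(y\cdot\nabla v)|_{\partial B_R}-B\psi,\qquad
\mathcal O_i=((x-\xi_i)\cdot\nabla g)|_{\partial B(\xi_i,r)}+A\chi_i
\]
extend to holomorphic $H$-valued functions of the boundary data in $H$ and of $\xi,\lambda,\mu,\delta_i^2$.
\end{lem}

\begin{proof}
For \eqref{core}, apply the implicit function theorem in $H^{s+1/2}(B_R)$.

For \eqref{outer}, pull back to a fixed domain by $x\mapsto x+\sum_i\vartheta_i(x)(\xi_i-\xi_i^0)$. Here $\vartheta_i$ is a cutoff equal to $1$ on $B(\xi_i^0,2r)$ and supported in $B(\xi_i^0,3r)$. The coefficients of the new operator are holomorphic in $\xi$, and the operator equals $\Delta$ near the spheres. Work with $W^{2,q}$ functions vanishing on $\partial\Om$, where $q>N$. By Hopf's lemma, division by $g^P$ maps this space boundedly into $L^\infty$. The binomial series then shows that $F_1$ is holomorphic near $(g^P,0)$, with values in $L^\infty$. Since $-\Delta-\lambda_0$ is invertible on the outer region, the implicit function theorem applies.

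The terms $B\psi$ and $-A\chi_i$ are the scaled radial derivatives of the interior and exterior harmonic extensions of the data. Subtract these extensions. The differences vanish on the spheres and, by local elliptic regularity, have Laplacians bounded in $H^{s+1/2}$ near them. Hence $\mathcal C$ and $\mathcal O_i$ are locally bounded in $H$. They are holomorphic as continuous functions on the sphere, and therefore holomorphic in $H$.
\end{proof}

\subsection{Charts}
A \emph{chart} at a limit point $P$ over $\lambda_0$ consists of the following objects:
\begin{itemize}
\item Dulac maps $f(z,T)\in\R^{n'}$ and $\lambda(z,T)\in\R$ at $0\in\R^n$, with $\lambda(0,\infty)=\lambda_0$;
\item a square Dulac matrix $M(z,\mu,T)$ at $(z,\mu)=(0,1)$;
\item a continuous injection $\Theta=(\lambda,u)$ from $\{f=0\}\subset W\times(T_0,\infty)$ into the solutions of \eqref{BN}.
\end{itemize}
We require the following properties.
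\begin{itemize}
\item[(C1)] For $\mu$ near $1$, the multiplicity of $\mu$ in \eqref{spec} at $\Theta(z,T)$ is $\dim\ker M(z,\mu,T)$.
\item[(C2)] $E\circ\Theta$ is the restriction of a real-analytic function on $W\times(T_0,\infty)$.
\item[(C3)] $\Theta(z,T)$ converges to $P$ as $(z,T)\to(0,\infty)$.
\end{itemize}

\begin{Prop}\label{chart}
Each limit point $P$ has one or two charts with the following property. Shrink $W$ and increase $T_0$ arbitrarily, and let $\mathcal U_P$ be the union of the images. If $P=u_0$ is a solution, add to $\mathcal U_P$ all $(\lambda_0,u)\in\cS$ with $E(u)=E(u_0)$. Then $P$ has a neighborhood $O_P$, among the limit points over $\lambda_0$, such that every sequence in $\cS$ converging to a point of $O_P$ eventually lies in $\mathcal U_P$.
\end{Prop}

\begin{proof}
\emph{Type} (b). Use the parameters $y=(\xi,\ell_2,\dots,\ell_m,\lambda)$ and $T$, and put
\[
\ell_1=0,\qquad L_i=T+\ell_i,\qquad\delta_i=(r/R)e^{-L_i},\qquad\kappa_i=r^{N-2}e^{\gamma\ell_i}.
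\]
Solve \eqref{neck} with data $(a_i,b_i)$ and length $L_i$, and denote the boundary values by $\mathcal N_{0,i}$ and $\mathcal N_{1,i}$. Then solve \eqref{core} and \eqref{outer} with
\[
\psi_i=R^{2-N}\mathcal N_{1,i},\qquad\chi_i=\kappa_i^{-1}\mathcal N_{0,i}.
\]
Define $\mathbf u=\delta_i^{-\gamma}v_i((x-\xi_i)/\delta_i)$ on the cores, by \eqref{h} on the necks, and $\mathbf u=\delta_1^\gamma g$ outside. This function is continuous.

In the physical variables,
\[
h^+=\delta_i^{-\gamma}|x-\xi_i|^{N-2}K\bigl(A+(x-\xi_i)\cdot\nabla\bigr)\mathbf u.
\]
Hence the normal derivatives agree on all interfaces, so that $\mathbf u$ solves \eqref{system} in $\Om$, exactly when
\begin{equation}\label{match}
a_i=\kappa_iK\mathcal O_i(\chi),\qquad b_i=-R^{N-2}K\mathcal C(\psi_i),\qquad1\le i\le m.
\end{equation}

Along a sequence converging to $P$, Lemma~\ref{capture} shows that each piece of $u_k$ is eventually the locally unique solution used above. Passing to the limit, we see that the arguments of $\mathcal O_i$ and $\mathcal C$ at $(w^P,y^0,\infty)$ are the base points of Lemma~\ref{DtN}, where $y^0=(\xi^0,\ell^0,\lambda_0)$. We also see that \eqref{match} holds there. By Proposition~\ref{neckprop} and Lemma~\ref{closure}(i), the right sides of \eqref{match} are Dulac maps.

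Let $w$ and $w'$ denote the first and second components of $(a_i,b_i)_{i\le m}$. The system \eqref{system} is triangular and linear in $\varphi$. Thus \eqref{match} has the form
\begin{equation}\label{fixed}
w=\Psi(w,y,T),\qquad w'=\Psi'(w,y,\mu,T)\,w',
\end{equation}
with $\Psi$ and $\Psi'$ Dulac. The operators $\partial_w\Psi$ and $\Psi'$ are compact, since they contain the factor $K$.

At the base point, $\mathrm I-\partial_w\Psi$ is Fredholm. Project the first equation onto its range and apply Lemma~\ref{closure}(ii). This expresses $w$ as a Dulac map of $(z,T)$, where $z$ consists of $y-y^0$ and the component of $w-w^P$ in the kernel. Let $f=0$ consist of the finitely many remaining equations, together with the conditions \eqref{gauge} for the first components of the $v_i$.

The operator $\mathrm I-\Psi'$ is Fredholm of index zero at the base point. Take the Schur complement of its invertible block. This is a square Dulac matrix $M$, whose kernel is isomorphic to that of $\mathrm I-\Psi'$. By linearity and uniqueness on each piece, the latter kernel is the eigenspace of \eqref{spec}. This proves (C1).

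Let $\Theta$ be given by the glued function $u$. It is positive on every piece and continuous in $(z,T)$. On the $i$-th core, $\delta_i^\gamma u$ is $C^2$-close to $U$ in the rescaled variable. On the $i$-th neck it is at most $2\alpha R^{2-N}<\alpha$. By \eqref{gauge}, $\xi_i$ is therefore the unique maximum point of $u$ in $B(\xi_i^0,r/2)$, and the maximum is $\alpha\delta_i^{-\gamma}$. Thus $(\lambda,u)$ determines $y$, $T$ and $w$, and $\Theta$ is injective.

Property (C2) holds separately on each piece. As $(z,T)\to(0,\infty)$, the construction gives $u\le C\sum U_{\delta_i,\xi_i}$, and the rescaled functions tend to $U$ on $B_R$. By unique continuation they tend to $U$ locally on $\R^N$. This is (C3).

Finally, consider a sequence converging to $P'$ near $P$. By Lemma~\ref{capture}, its pieces eventually lie in the neighborhoods of uniqueness, $T\to\infty$, and $(w,y)$ tends to a point that depends continuously on $P'$. This gives $O_P$.

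\emph{Type} (a). Suppose $u_0>0$. By Hopf's lemma, $u\mapsto u^p$ and $u\mapsto u^{p-1}$ are holomorphic from a neighborhood of $u_0$ in $\{u\in C^1(\overline\Om):u|_{\partial\Om}=0\}$ into $L^\infty$. Put $\lambda=\lambda_0\pm e^{-T}$. Applying $(-\Delta)^{-1}$ to \eqref{system} gives a system of the form \eqref{fixed}, with $w=u$ and $w'=\varphi$. The same reduction gives two charts, which contain all nearby solutions with $\lambda\ne\lambda_0$.

Now carry out this reduction at $\lambda=\lambda_0$, and apply Proposition~\ref{cells} to the resulting functions, which do not depend on $T$. The nearby solutions are covered by analytic images of finitely many connected manifolds. On each image the action functional, which equals $E/N$ at solutions, has zero derivative and is constant. Thus $E$ takes finitely many values on the nearby solutions. By continuity,
\begin{equation}\label{locconst}
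E\text{ is locally constant on }\{u:(\lambda_0,u)\in\cS\}.
\end{equation}
This gives $O_P$.

If $(\lambda_0,u_0)=(\lambda_1,0)$, put $\lambda=\lambda_1-e^{-T}$ and $u=e^{-T/(p-1)}w$. Then
\[
-\Delta w=\lambda w+e^{-T}w^p,\qquad\int_\Om w^p\phi_1=\int_\Om w\phi_1.
\]
Along a sequence converging to $P$, the functions $u_k/\|u_k\|_\infty$ tend in $C^1$ to a multiple of $\phi_1$. By the integral identity, $w_k$ therefore tends to a fixed positive multiple of $\phi_1$. The preceding argument applies at this function.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S5}

We first pass to a finite number of charts.

\begin{lem}\label{cover}
Fix $\lambda_0\in[0,\lambda_1]$, and choose $\mathcal U_P$ as in Proposition~\ref{chart} for each limit point $P$ over $\lambda_0$. For some $\epsilon>0$, finitely many of these sets cover $\cS\cap\{|\lambda-\lambda_0|<\epsilon\}$.
\end{lem}

\begin{proof}
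By second countability, countably many neighborhoods $O_{P_1},O_{P_2},\dots$ cover the limit points. If the lemma fails, there are $(\lambda_k,u_k)\in\cS$ outside $\mathcal U_{P_1}\cup\dots\cup\mathcal U_{P_k}$ with $\lambda_k\to\lambda_0$. By Lemma~\ref{comp}, a subsequence converges to a point of some $O_{P_j}$. This contradicts Proposition~\ref{chart}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Fix $\lambda_0$. In each chart over $\lambda_0$, apply Proposition~\ref{cells} to the components of $f$, to $\lambda-\lambda_0$, and to all minors of $M(z,1,T)$. Keep the cells on which $f=0$. By (C1), the nullity is constant on each of them. The eigenvalues are continuous and the cells are connected, so the index is constant as well. We call the pair $(\ind,\nul)$ the type of the cell.

On a one-dimensional cell, $\lambda$ belongs to $\overline\KK$ and tends to $\lambda_0$. By Lemma~\ref{hardy}, we may increase $T_0$ so that either $\lambda\equiv\lambda_0$ or $d\lambda/dT$ never vanishes on the cell.

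By Lemma~\ref{cover}, the images of finitely many cells cover $\cS$ over $0<|\lambda-\lambda_0|<\epsilon$. Let $J\subset(0,\lambda_1)$ be one of the two halves of this set. The range of $\lambda$ on a cell is an interval. After decreasing $\epsilon$, each range either contains $J$ or is disjoint from it. Consider the cells of type $(j,k)$ whose range contains $J$.

Suppose one of them has dimension at least two. For each value in $J$, the corresponding level set of $\lambda$ disconnects this cell. A countable set cannot disconnect a connected manifold of dimension at least two. Since $\Theta$ is injective, (ii) holds on $J$.

Otherwise, these cells give finitely many continuous graphs over $J$. Two graphs from the same chart are disjoint. Two graphs from different limit points have different limits by (C3), so they are disjoint after $\epsilon$ is decreased again. Thus (i) holds on $J$. Nondegenerate solutions are isolated for fixed $\lambda$, hence countable, so this is the only possibility when $k=0$.

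Cover $[0,\lambda_1]$ by finitely many of the intervals $|\lambda-\lambda_0|<\epsilon$, including those centered at $0$ and $\lambda_1$. Let $s_0,\dots,s_q$ be their centers. On each interval $I$ between consecutive centers, the alternative and the number $n$ are locally constant, hence constant. In case (i) the solutions form a finite covering space of $I$, which is a disjoint union of graphs. Finitely many types occur, since finitely many cells are used.

Finally, let $(\lambda_*,u_*)$ be a turning point. A disc admits no continuous injection into an interval, so the images of cells of dimension at least two avoid a neighborhood of this point. If $\lambda_*$ were not a center, the point would lie on a one-dimensional cell along which $\lambda$ is strictly monotone. This is impossible at an extremum, so $\lambda_*$ is a center. The point is then a limit of points with $\lambda\ne\lambda_*$ on one of the one-dimensional cells over $\lambda_*$. On such a cell, $\lambda\to\lambda_*$ forces $T\to\infty$. By (C3), the turning point is one of the finitely many chosen limit points.
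\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{S6}

We refine the cells so that $\lambda$ has constant rank.

\begin{lem}\label{rank}
Let $Z$ be a basic set and $\lambda$ a scalar Dulac function. There are finitely many connected analytic manifolds in $Z$ which cover the part of $Z$ near $(0,\infty)$, and on each of which $\lambda$ is either constant or has no critical point.
\end{lem}

\begin{proof}
We use induction on the largest dimension of a manifold contained in $Z$, starting with the empty set. By Proposition~\ref{cells} we may assume that $Z$ is a cell, and that $\lambda$ is not constant on it. Let $D$ be the sum of the squares of the maximal minors of the Jacobian of $(Q_1,\dots,Q_d,\lambda)$. This is a Dulac function, and $Z\cap\{D=0\}$ is the critical set of $\lambda$ on $Z$.

By analyticity, this basic set is nowhere dense in $Z$. The induction hypothesis therefore applies to it. By Proposition~\ref{cells} again, the part of $Z\cap\{D>0\}$ in a suitable smaller neighborhood has finitely many components. They are open in $Z$, and $\lambda$ has no critical point on them.
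\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
In each chart, apply Lemma~\ref{rank} to the sets $\{f=0,\ \lambda>0\}$ and $\{f=0,\ \lambda=0\}$. By Lemma~\ref{cover} and the compactness of $[0,\lambda_1]$, the diagram consists of finitely many points and the images under $(\lambda,E)$ of finitely many of the resulting manifolds $\mathcal M$.

By \eqref{locconst}, $E$ is constant on connected subsets of the level sets of $\lambda$ in $\mathcal M$. If $\lambda$ is constant on $\mathcal M$, the image is thus a point.

Otherwise $\lambda$ is a submersion, and by (C2) we have locally $E=e(\lambda)$ with $e$ real-analytic. Continue one such germ to a maximal open interval, and call the result $e_*$. The set of points of $\mathcal M$ near which $E=e_*(\lambda)$ is open. It is also closed. Indeed, at a limit of such points the local germ agrees with $e_*$ on an interval, so it extends $e_*$, and maximality applies. Since $\mathcal M$ is connected, its image is the graph of $e_*$ over the open interval $\lambda(\mathcal M)$.
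\end{proof}

\section{Proof of Theorem~\ref{T3}}\label{S7}

Let the branch have type $(j,k)$. By Section~\ref{S5}, near $\lambda_0$ it is the image of a one-dimensional cell $z=z(T)$ in a chart at a limit point $P$, and $T\to\infty$ as $\lambda\to\lambda_0$. Property (C3) gives the stated convergence.

Suppose $P$ has type (b). Then $\rho=(r/R)e^{-T}$, and $\lambda-\lambda_0$ and the components of $\xi_i-\xi_i^0$ are linear functions of $z$. Proposition~\ref{cells}(iii) and Lemma~\ref{hardy} prove the assertion for these quantities.

Now let $\mu_\ell(T)\to1$. Apply Proposition~\ref{cells}, in the variables $(z,\mu-1)$, to
\[
f,\qquad\lambda-\lambda_0,\qquad\text{the minors of }M(z,1,T),\qquad\det M(z,\mu,T).
\]
Choose the neighborhood so small that $|\lambda-\lambda_0|$ is less than the length of $I$. For large $T$, the continuous curve $(z(T),\mu_\ell(T),T)$ lies in this neighborhood.

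Consider a cell that meets the curve. On it we have $f=0$ and $\lambda\in I$, the solution has type $(j,k)$, and $\mu$ is an eigenvalue of \eqref{spec}. Since $\cS_{j,k}(\lambda)$ is finite and the spectrum is discrete, every level set of $\lambda$ in the cell is countable. As in Section~\ref{S5}, the cell must be one-dimensional.

The curve thus lies in a finite disjoint union of continuous graphs over $T$, and hence in one of them. By Proposition~\ref{cells}(iii), $\mu_\ell-1\in\overline\KK$. Lemma~\ref{hardy} shows that it vanishes identically or satisfies \eqref{rate}.\qed

\end{document}
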